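# A Tracy–Widom law for isotropic matrix sums and random Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Tracy–Widom law for the extreme eigenvalues of $m^{-1/2}(Z_1+\dots+Z_m)$, where the $Z_j$ are i.i.d. bounded $N\times N$ Hermitian matrices with the mean and covariance of GOE, GUE or GSE. The only other assumption is $m/N^{2/3}\to\infty$. The result covers sums of random group elements in every large irreducible representation of every compact group, as well as sums of random Pauli strings. For $\mathrm{SL}_2(\mathbb F_p)$ with $m\gg p^{2/3}$ random generators, it shows that the Schreier graph on the projective line is Ramanujan with probability about $0.69$, while the Cayley graph is Ramanujan with probability tending to zero. Rivin and Sardari predicted this dichotomy from experiments with fixed $m$.

*MSC:* 60B20, 60B15, 05C48.

## 1. Introduction

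Let $G$ be an $N\times N$ matrix from GOE, GUE or GSE, normalized by
$$
\mathbf E\,G_{ab}G_{cd}=N^{-1}(\delta_{ad}\delta_{bc}+J_{ac}J_{bd}). \tag{1}
$$
Here $J=I$ for GOE and $J=0$ for GUE. For GSE, $J$ is the standard symplectic matrix, and $G$ is a complex matrix of even size with double eigenvalues. In each case the extreme eigenvalues have Tracy–Widom fluctuations of size $N^{-2/3}$ about $\pm2$; see [3, 15].

Call a Hermitian random matrix $Z$ *isotropic* if it has mean zero and covariance (1), and satisfies $Z=JZ^{\mathsf T}J^{-1}$ when $J\ne0$. For independent copies $Z_j$ of $Z$, put
$$
X=m^{-1/2}\sum_{j=1}^mZ_j .
$$
If $\|Z\|$ is bounded and $m$ exceeds a power of $\log N$, the spectrum of $X$ is close to $[-2,2]$, by the universality principle of Brailovskaya and van Handel [5]. That principle gives no information at the scale of the fluctuations, and [5] raises the problem of finding a general statement at that scale.

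We give such a statement for isotropic sums in the range
$$
m/N^{2/3}\to\infty . \tag{2}
$$
This range allows far fewer summands than rows. The entries of a summand may depend on each other in any way.

Write $\langle H\rangle=N^{-1}\operatorname{tr}H$. For Hermitian $H$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_N$, let
$$
\mathfrak e_k(H;L_\pm)=N^{2/3}\big(\lambda_j-L_+,\ \lambda_{N+1-j}-L_-\big)_{j\le k}.
$$

**Theorem 1.** *Let $Z$ be isotropic with $\|Z\|\le B$ for a fixed $B$, and let $N\to\infty$ subject to (2). Put*
$$
a=\frac1m\sum_{j=1}^m\big(\langle Z_j^2\rangle-1\big),\qquad \kappa=\frac{\mathbf E\langle Z^3\rangle}{\sqrt m},\qquad L_\pm=\pm(2+a)+\kappa . \tag{3}
$$
*Then, for every fixed $k$ and every bounded continuous $f$,*
$$
\mathbf E f\big(\mathfrak e_k(X;L_\pm)\big)-\mathbf E f\big(\mathfrak e_k(G;\pm2)\big)\to0 .
$$
*In particular, $N^{2/3}(\lambda_1(X)-L_+)$ has the same Tracy–Widom limit as $N^{2/3}(\lambda_1(G)-2)$.*

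*Remark.* Both $a$ and $\kappa$ can be of order $m^{-1/2}$, and so much larger than $N^{-2/3}$. Condition (2) says exactly that corrections of the next order, $1/m$, are negligible. We do not prove that (2) is necessary.

### 1.1. Two applications

*Random Cayley graphs.* Let $g_1,\dots,g_m$ be independent Haar distributed elements of a finite or compact group. For an irreducible unitary representation $\rho$ of dimension $N$ and character $\chi$, set
$$
A_\rho=\sum_{j=1}^m\big(\rho(g_j)+\rho(g_j)^{-1}\big).
$$
For a finite group, the spectrum of the $2m$-regular Cayley graph is the union of the spectra of the $A_\rho$.

Rivin and Sardari [17] studied these matrices numerically for $\mathrm{SL}_2(\mathbb F_p)$ and fixed $m$. They conjectured random matrix statistics within each representation, and independence between representations. They also predicted that the Schreier graph on $\mathbb P^1(\mathbb F_p)$ is Ramanujan with positive probability, and that the Cayley graph is not. Here *Ramanujan* means that all eigenvalues but the largest lie in $[-2\sqrt{2m-1},\,2\sqrt{2m-1}]$.

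In the range (2), we prove this picture at the spectral edge for every group. The group and the representation may vary arbitrarily with $N$.

**Corollary 2.** *Under (2), the conclusion of Theorem 1 holds for $X=A_\rho/\sqrt{2m}$, with*
$$
a=\frac1{mN}\sum_{j}\operatorname{Re}\chi(g_j^2),\qquad \kappa=\frac{\mathbf E\chi(g_1^3)}{N\sqrt{2m}} .
$$
*The ensemble is GOE, GUE or GSE according as $\rho$ is of real, complex or quaternionic type. If*
$$
\mathbf E|\chi(g_1^2)|^2=O(N^{4/3}),\qquad \mathbf E\chi(g_1^3)=O(N^{2/3}), \tag{4}
$$
*the conclusion also holds for $A_\rho/\sqrt{2m-1}$ with $L_\pm=\pm2$. For a fixed number of representations whose dimensions diverge and satisfy (2), no two of them equivalent or dual, the vectors $\mathfrak e_k$ are asymptotically independent.*

Let $F_1$ be the GOE Tracy–Widom distribution function, so that $F_1(0)\approx0.83$.

**Corollary 3.** *Choose $m$ independent uniform elements of $\mathrm{SL}_2(\mathbb F_p)$, where $p\to\infty$ and $m/p^{2/3}\to\infty$.*

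*(i) The second eigenvalue $\lambda_2$ of the Schreier graph on $\mathbb P^1(\mathbb F_p)$ satisfies $p^{2/3}(\lambda_2/\sqrt{2m-1}-2)\Rightarrow F_1$. This graph is Ramanujan with probability $\mathbf P(\|G\|\le2)+o(1)$, where $G$ is GOE of size $p$.*

*(ii) The Cayley graph is Ramanujan with probability tending to zero.*

The probability in (i) is at least $2F_1(0)-1-o(1)$. Since the two edges of GOE are asymptotically independent (see [19, 13]), its limit is $F_1(0)^2\approx0.69$. The case of fixed $m$ remains open.

*Sparse Pauli Hamiltonians.* Let $N$ be a power of two. Let $Q_j$ be independent uniform tensor products of the four Pauli matrices, and let $s_j$ be independent uniform signs. Chen, Dalzell, Berta, Brandão and Tropp [6] compared the norm and the density of states of $H=m^{-1/2}\sum_j s_jQ_j$ with those of GUE. Altland et al. [2] argued that, in Hamiltonians with few random parameters, collective fluctuations wash out the random matrix edge. We find that $o(N)$ terms are enough to retain it.

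**Corollary 4.** *Under (2), the conclusion of Theorem 1 holds for $H$, with GUE and $L_\pm=\pm2$.*

### 1.2. Outline of the argument

Polynomials of degree about $N^{1/3}$ resolve individual eigenvalues at the edge. A direct expansion of their traces in the $Z_j$ is hard to control. The number of ways in which summands can repeat grows factorially, and we know only their second moments.

We therefore gather all the higher moments into one matrix. Let $G'$ be an independent Gaussian matrix and $Y=X+\mathrm iG'$. In the expectation of any polynomial, $X$ may be replaced by $G+Y$. After integration over $G$, only traces of powers of $Y$ remain.

The summands of $Y$ have vanishing first and second moments. Adding them one at a time, as in Lindeberg's method, shows that $\langle Y^k\rangle$ is of order $C^kN^{-2/3}$ once there are $N^{2/3}$ summands. The exceptions are the terms $a$ and $\kappa$ at $k=2,3$. We absorb these into the recurrence that defines our polynomials.

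The factor $C^k$ is too large when $k$ is of order $N^{1/3}$. To remove it, we use that an unnormalized moment of $Y$ of degree $K$ is a polynomial of degree at most $K/3$ in the number of summands. Extrapolating from about $N^{2/3}$ summands to $m$ summands gains a factor $(CN^{2/3}/m)^{K/6}$. Under (2), this makes the whole expansion summable.

### 1.3. Related work

For the sums in Theorem 1, the results of [5] locate the edge with an error of order $N^{-1/2}\log^{1/2}N+m^{-1/6}\log^{2/3}N$. They imply that random Cayley graphs of finite simple groups with polylogarithmically many generators are nearly Ramanujan. Tropp [20] gives another approach to such universality laws. These results allow general covariances and much smaller $m$ than ours, but they do not identify fluctuations. Edge universality for correlated entries is proved in [1] under decay of correlations, which we do not assume.

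For uniformly random regular graphs, the Tracy–Widom law is due to He [10] for degrees above $N^{2/3+\epsilon}$, to Huang and Yau [14] for small polynomial degrees, and to Huang, McKenzie and Yau [13] for fixed degree. Those proofs use local switchings of edges, which are not available in a Cayley graph. We know of no earlier Tracy–Widom theorem for the graphs of Corollary 3 or the Hamiltonians of Corollary 4. A random shift of the edge like our $a$ occurs for sparse Erdős–Rényi graphs [12].

Several of our tools have precedents. Chebyshev polynomials of degree $N^{1/3}$, reduced diagrams, and a transform in the square root of the distance to the edge come from Feldheim and Sodin [8] and Sodin [18], who built on Soshnikov [19]. Adding an imaginary Gaussian is the classical way to represent Wick ordering. Polynomial interpolation in $1/N$ is the basis of the work of Chen, Garza-Vargas, Tropp and van Handel [7]. Our interpolation is in the number of summands, with $N$ held fixed.

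### 1.4. Organization and notation

Section 2 states a comparison theorem for polynomials, and Section 3 deduces Theorem 1 from it. Section 4 supplies the proofs deferred from those sections. Sections 5 and 6 treat several sums and the corollaries.

Throughout,
$$
n=N^{1/3},\qquad \delta=(n^2/m)^{1/6}\to0 .
$$
For a random scalar or matrix $A$, we write $\|A\|_q=(\mathbf E\|A\|^q)^{1/q}$, where $\|A\|$ is the operator norm. Constants $C$ may depend on $B$ and on fixed parameters such as $r$ and $\Lambda$, and may change from line to line. All estimates are for large $N$. The Chebyshev polynomials are $T_\ell$ and $U_\ell$.

## 2. Polynomials: The comparison up to degree $N^{1/3}$

We first make the summands traceless. By (1), $\mathbf E\langle Z\rangle^2\le2N^{-2}$ and $\mathbf E\langle Z^2\rangle=1+O(N^{-1})$. Replace each $Z_j$ by $Z_j-\langle Z_j\rangle I$, let $\zeta$ be an independent copy of $\langle G\rangle$, and redefine
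$$
X=\frac1{\sqrt m}\sum_jZ_j+\zeta I,\qquad a=\frac1m\sum_j\alpha_j,\qquad \kappa=\frac{\mathbf E\langle Z_1^3\rangle}{\sqrt m},
$$
where $\alpha_j=\langle Z_j^2\rangle-\mathbf E\langle Z_j^2\rangle$. This changes $X$, $a$ and $\kappa$ by $O_{\mathbf P}(N^{-1})$, so it suffices to prove Theorem 1 for the new quantities. We use them in Sections 2–4.

Let $G_j$ be independent copies of $G-\langle G\rangle I$, and put
$$
W_j=Z_j+\mathrm iG_j,\qquad Y=m^{-1/2}\sum_{j=1}^mW_j .
$$
Since $Z_j$ and $G_j$ have the same covariance,
$$
\mathbf EW_j=0,\qquad \mathbf E\,W_j\otimes W_j=0,\qquad \operatorname{tr}W_j=0. \tag{5}
$$
Take $G$ independent of all these variables. Its trace is independent of its traceless part. By Wick's formula, all moments of positive degree of the entries of $G-\langle G\rangle I+\mathrm im^{-1/2}\sum_j G_j$ vanish. Hence, for any polynomial $F$ in the matrix entries and in $a$,
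$$
\mathbf EF(X,a)=\mathbf EF(G+Y,a). \tag{6}
$$

Define monic polynomials $P_\ell$ by
$$
\sum_{\ell\ge0}P_\ell(x)t^\ell=\big(1-xt+(1+a)t^2+\kappa t^3\big)^{-1}. \tag{7}
$$
When $a=\kappa=0$, they reduce to $U_\ell(x/2)$. For a sequence $b=(b_\ell)$, let
$$
S_b=\sum_\ell b_\ell\operatorname{tr}P_\ell(X),\qquad S^G_b=\sum_\ell b_\ell\operatorname{tr}U_\ell(G/2).
$$

**Theorem 5.** *Fix $r$ and $\Lambda$. Let $b^1,\dots,b^r$ be deterministic real sequences supported on $0\le\ell\le\Lambda n$, with $|b^j_\ell|\le(\ell+1)/N$. Then*
$$
\Big|\mathbf E\prod_{j}S^G_{b^j}\Big|\le C,\qquad \Big|\mathbf E\prod_{j}S_{b^j}-\mathbf E\prod_{j}S^G_{b^j}\Big|\le C\delta .
$$

The proof, in Section 4.1, has three steps.

1. Bound the traces of powers of $Y$ for any number $M\ge n^2$ of summands, allowing losses exponential in the degree.
2. Turn these losses into gains by extrapolating in $M$.
3. Integrate over $G$ in (6), and sum the resulting ribbon graphs.

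## 3. Eigenvalues: From polynomials to the edge

Call a sequence of real polynomials $p=p_N$ *admissible* if, for some constant $\Lambda$,
$$
\deg p\le\Lambda n,\qquad |p(x)|\le\Lambda\big(1+n^2(4-x^2)\big)^{-2}\quad\text{on }[-2,2].
$$
The following deterministic lemma is proved in Section 4.2.

**Lemma 6.** *Let $p$ be admissible. For complex $a,\kappa$ with $|a|,|\kappa|\le1/n$, write*
$$
p\Big(\frac{x-\kappa}{1+a/2}\Big)=\sum_{\ell\le\Lambda n}b_\ell(a,\kappa)P_\ell(x).
$$
*Then $b_\ell$ is holomorphic and $|b_\ell(a,\kappa)|\le C(\ell+1)/N$.*

Let $\Omega=\{|a|\le\delta/n\}$. Since $\mathbf Ea^2\le C/m$, we have $\mathbf P(\Omega^c)\le C\delta^4$. Also $n|\kappa|\le C\delta^3\le\delta$. On $\Omega$, set $\widetilde X=(X-\kappa I)/(1+a/2)$.

**Proposition 7.** *For admissible $p_1,\dots,p_r$,*
$$
\mathbf E\Big[\mathbf 1_\Omega\prod_j\operatorname{tr}p_j(\widetilde X)\Big]=\mathbf E\prod_j\operatorname{tr}p_j(G)+O(\delta),
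$$
*and both sides are bounded.*

*Proof.* Fix an admissible $p$. By Lemma 6 and Cauchy's estimates,
$$
b_\ell(a,\kappa)=\sum_{i,j\ge0}(na)^i(n\kappa)^jb^{ij}_\ell,\qquad |b_\ell^{ij}|\le C(\ell+1)/N,
$$
with real deterministic coefficients. So $\operatorname{tr}p(\widetilde X)=\sum_{i,j}(na)^i(n\kappa)^jS_{b^{ij}}$ on $\Omega$. For each fixed even $q$, Theorem 5 bounds $\|S_{b^{ij}}\|_q$ uniformly in $i,j$. Therefore
$$
\big\|\mathbf 1_\Omega\big(\operatorname{tr}p(\widetilde X)-S_{b^{00}}\big)\big\|_q\le C\delta .
$$
Make this replacement in each factor. By Cauchy–Schwarz, removing $\mathbf 1_\Omega$ then costs $O(\delta^2)$. Since $S^G_{b^{00}}=\operatorname{tr}p(G)$, Theorem 5 finishes the proof. ∎

We need two known facts about $G$.

**(G1)** At either edge, the $k$ extreme rescaled eigenvalues converge in law. The limit of $n^2(\lambda_1(G)-2)$ has right tail at most $Ce^{-cx^{3/2}}$ [15].

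**(G2)** For fixed $L$, the number of eigenvalues of $G$ above $2-L/n^2$ has exponential moments bounded uniformly in $N$.

For GUE, the number in (G2) is a sum of independent Bernoulli variables with bounded total mean [3]. The other cases follow from two identities of [9] for the unscaled ensembles. Every second point of the union of independent GOE spectra of sizes $N$ and $N+1$ forms a GUE spectrum. Every second point of a GOE spectrum of odd size forms a GSE spectrum.

*Proof of Theorem 1.* With $d_1=\lceil n\rceil$ and $d_2=\lceil\sqrt2\,n\rceil$, let
$$
\omega(x)=\sum_{i=1}^2\big(U_{d_i-1}(x/2)/d_i\big)^4 .
$$
This polynomial is admissible, even, nonnegative, and increasing on $[2,\infty)$. Locally uniformly in $\xi\in\mathbb R$,
$$
\omega(2+\xi/n^2)\to\omega_\infty(\xi)=\Big(\frac{\sinh\sqrt\xi}{\sqrt\xi}\Big)^4+\Big(\frac{\sinh\sqrt{2\xi}}{\sqrt{2\xi}}\Big)^4 .
$$
The limit is strictly positive, because $\sqrt2$ is irrational. It tends to infinity as $\xi\to+\infty$.

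Represent an eigenvalue $\lambda$ by the point $(\operatorname{sgn}\lambda,\ n^2(|\lambda|-2))$ of $\mathcal R=\{\pm1\}\times\mathbb R$. Let $\mu$ give mass $\mathbf 1_\Omega\,\omega(\lambda)^2$ to each eigenvalue of $\widetilde X$, and let $\nu_r=\mathbf E\mu^{\otimes r}$. Define $\nu_r^G$ in the same way from $G$, without the indicator.

*Tightness.* For $\epsilon=\pm1$ and $y\ge0$, consider
$$
q(x)=\tfrac14(2+\epsilon x)\,T_{\lfloor yn\rfloor}(\epsilon x/2).
$$
As a function of $(\epsilon',\xi)\in\mathcal R$, it converges locally uniformly to $\mathbf 1_{\epsilon'=\epsilon}\cosh(y\sqrt\xi)$. Put $\ell=\lfloor yn\rfloor+1$. Given $\eta>0$, there is $L$ such that, for large $N$,
$$
\omega^2\max(1,|q|)\le\eta\,\big(\omega+\omega^3T_\ell(x/2)^2\big)\quad\text{whenever }\big||x|-2\big|>L/n^2 . \tag{8}
$$
Indeed, for such $x$ in $[-2,2]$, we have $|q|\le1$ and $\omega\le\eta$. For such $x$ outside $[-2,2]$, we have $\omega\ge1/\eta$, and $|q|\le|T_\ell(x/2)|$ by Chebyshev's extremal inequality.

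The polynomials $\omega^2q$ and $\omega^2(1+q^2)$, and the right side of (8), are admissible. Proposition 7 and (8) therefore show that $\nu_r$ and $\nu_r^G$ are bounded and tight. They also show that products of functions $q$, one in each coordinate, are uniformly integrable.

Any subsequence thus has a further subsequence along which, for all $r$, these measures converge weakly to limits $\bar\nu_r$ and $\bar\nu^G_r$. By Proposition 7, on each of the $2^r$ components of $\mathcal R^r$,
$$
\int\prod_j\cosh\big(y_j\sqrt{\xi_j}\big)\,d\bar\nu_r=\int\prod_j\cosh\big(y_j\sqrt{\xi_j}\big)\,d\bar\nu^G_r\qquad\text{for all }y\in\mathbb R^r. \tag{9}
$$

*Identification of the limit.* Since $y_j=0$ is allowed, (9) remains true with each factor replaced by the positive function $2+\cosh(y_j\sqrt{\xi_j})$. Average over independent $y_j\sim\mathcal N(0,2s_j)$. By Tonelli's theorem, $\prod_j(2+e^{s_j\xi_j})$ has the same integral under both measures, for all $s_j\ge0$.

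These integrals are finite, because Cauchy–Schwarz and (G1) give $\bar\nu_r^G(\max_j\xi_j>x)\le Ce^{-cx^{3/2}}$. Taking some of the $s_j$ equal to zero and forming linear combinations, we see that the Laplace transforms agree on the positive orthant. Hence $\bar\nu_r=\bar\nu^G_r$.

Let $\phi$ be continuous and compactly supported on $\mathcal R$. Dividing by $\omega_\infty^2$ shows that the sums of $\phi$ over the eigenvalues of $\widetilde X$ (on $\Omega$) and of $G$ have the same limiting moments. By (G2), these moments determine the law. So the two point processes have the same limit along the subsequence.

Finally, no eigenvalue escapes to $\xi=+\infty$, since
$$
\mathbf P\big(\Omega,\ \|\widetilde X\|>2+L/n^2\big)\le C/\omega(2+L/n^2).
$$
With (G1), it follows that $\mathfrak e_k(\widetilde X;\pm2)$ and $\mathfrak e_k(G;\pm2)$ have the same subsequential limits. Since $\mathfrak e_k(X;L_\pm)=(1+a/2)\,\mathfrak e_k(\widetilde X;\pm2)$, the theorem follows. ∎

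## 4. Proofs for a single sum

### 4.1. Proofs from Section 2

#### 4.1.1. Preliminaries

*Martingale inequalities.* For complex martingale differences $d_j$ and $q\ge2$, the inequalities of Rio [16] and Hitczenko [11] give
$$
\Big\|\sum d_j\Big\|_q\le C\sqrt q\,\Big(\sum\|d_j\|_q^2\Big)^{1/2}, \tag{10}
$$
$$
\Big\|\sum d_j\Big\|_q\le Cq\,\Big\|\sum\mathbf E_{j-1}|d_j|^2\Big\|_{q/2}^{1/2}+Cq\,\Big(\sum\mathbf E|d_j|^q\Big)^{1/q}. \tag{11}
$$

*Varying the number of summands.* Keep $N$ and the law of $Z$ fixed. Write $\mathbf E^{(M)}$ for expectation when $Y$, $a$ and $\kappa$ are formed with $M$ summands in place of $m$. In Lemmas 8 and 9 the number of summands is any $M\ge n^2$, the constants do not depend on $M$, and $Y_j=M^{-1/2}\sum_{i\le j}W_i$.

**Lemma 8.** *For $1\le q\le\Lambda n$ and $j\le M$, we have $\|W_j\|_q+\|Y_j\|_q\le C$.*

*Proof.* Gaussian concentration gives $\|G_j\|_q\le C(1+\sqrt{q/N})$. This handles $W_j$ and the Gaussian part of $Y_j$. By Jensen's inequality, it remains to bound $S=M^{-1/2}\sum_{j\le M}Z_j$.

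Let $k=\lceil\log N\rceil$. As in (6), $\mathbf E\operatorname{tr}S^{2k}=\mathbf E\operatorname{tr}(G_0+Y)^{2k}$, where $G_0$ is a further copy of $G_1$. Expand this into $2^{2k}$ words. A word with $K$ letters $Y$ is $M^{-K/2}$ times a sum over $K$-tuples of indices.

By (5), a tuple contributes only if each of its indices occurs at least three times. There are at most $K^KM^{K/3}\le M^{K/2}$ such tuples, since $K\le2k\le M^{1/6}$. Each contributes at most $NC^{2k}$. Hence $\mathbf E\|S\|\le C$.

Now $\|S\|$ is the supremum of $\pm M^{-1/2}\sum_j v^*Z_jv$ over signs and unit vectors $v$. The terms are bounded by $C/\sqrt M$, and their total variance is at most $2/N$. Bousquet's inequality [4, Chapter 12] gives
$$
\mathbf P\big(\|S\|>2\mathbf E\|S\|+C\sqrt{t/N}+Ct/\sqrt M\big)\le e^{-t}.
$$
So $\|S\|_q\le C(1+\sqrt{q/N}+q/\sqrt M)\le C$. ∎

#### 4.1.2. Step 1: Traces of $Y$

**Lemma 9.** *Let $k\ge1$, $q\ge2$ and $kq\le\Lambda n$. For $j\le M$ and deterministic matrices $A_i$ with $\|A_i\|\le1$,*
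$$
\|\langle Y_jA_1\cdots Y_jA_k\rangle\|_q\le C^kq/n . \tag{12}
$$
*Moreover, $\|a\|_q+|\kappa|\le Cq/n$, and*
$$
\big\|\langle Y^k\rangle-a\mathbf 1_{k=2}-\kappa\mathbf 1_{k=3}\big\|_q\le C^kq^2/n^2 . \tag{13}
$$

*Proof.* The bound on $a$ follows from (10), and the bound on $\kappa$ is immediate.

Let $f(Y)=\langle YA_1\cdots YA_k\rangle$, so that $f(0)=0$. Write
$$
f(Y_j)-f(Y_{j-1})=\sum_{s=1}^k\Delta_j^s,
$$
where $\Delta^s_j$ collects the terms with $s$ factors $W_j/\sqrt M$. By (5), $\Delta_j^1$ and $\Delta_j^2$ are martingale differences. Hölder's inequality and Lemma 8 give
$$
\|\Delta_j^s\|_{2q}\le C^kM^{-s/2}. \tag{14}
$$

For $s=1$, isotropy gives a much smaller variance. By (1), $\mathbf E|\langle AW_j\rangle|^2\le4\|A\|^2/N^2$ for deterministic $A$. Consequently
$$
\big\|\mathbf E_{j-1}|\Delta^1_j|^2\big\|_{q/2}^{1/2}\le C_0^k/(N\sqrt M)
$$
for some constant $C_0$. Suppose that $R\ge C_0^k/n^2$ and that $\|\Delta_j^1\|_{2q}\le Rn/\sqrt M$ for all $j$. Since $M\ge n^2$,
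$$
\sum_j\mathbf E|\Delta_j^1|^q\le\sum_j\|\Delta_j^1\|_2\,\|\Delta_j^1\|_{2q}^{q-1}\le C_0^kn^{-2}R^{q-1}\le R^q .
$$
Then (11) yields
$$
\Big\|\sum_j\Delta_j^1\Big\|_q\le CqR. \tag{15}
$$

By (14), we may take $R=C^k/n$. By (10), the terms with $s=2$ contribute at most $C^k\sqrt{q/M}$. By the triangle inequality, those with $s\ge3$ contribute at most $C^k/\sqrt M$. The same bounds hold for partial sums. This proves (12), for every fixed $\Lambda$.

For (13), take all $A_i=I$. The case $k=1$ is trivial, as $\langle Y\rangle=0$. For $s<k$, each term of $\Delta_j^s$ contains $Y_{j-1}$. Conditioning on $W_j$ and applying (12) improves (14) to
$$
\|\Delta_j^s\|_{2q}\le C^kM^{-s/2}q/n\qquad(s<k).
$$
Now (15) applies with $R=C^kq/n^2$. By (10), the terms with $s=2<k$ contribute at most $C^kq^{3/2}/n^2$. By the triangle inequality, those with $s=3<k$ contribute at most $C^kq/n^2$, and those with $s\ge4$ at most $C^k/M$.

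Two cases remain. For $s=k=2$,
$$
\sum_j\Delta_j^2-a=\frac1M\sum_j\big(2\mathrm i\langle Z_jG_j\rangle-\langle G_j^2\rangle+\mathbf E\langle G_j^2\rangle\big).
$$
The summands are independent and centered. By Gaussian hypercontractivity, their $L^q$ norms are at most $Cq/N$. For $s=k=3$, we have $\mathbf E\langle W_j^3\rangle=\mathbf E\langle Z_j^3\rangle$, so
$$
\sum_j\Delta_j^3-\kappa=M^{-3/2}\sum_j\big(\langle W_j^3\rangle-\mathbf E\langle W_j^3\rangle\big).
$$
In both cases (10) gives the required bound. ∎

#### 4.1.3. Step 2: Extrapolation in the number of summands

Give weight $1$ to the entries of $Y$, weight $2$ to $a$, and weight $3$ to $\kappa$.

**Lemma 10.** *If $\Pi(Y,a,\kappa)$ is a homogeneous polynomial of weight $K$, with $1\le K\le\Lambda n$, then*
$$
|\mathbf E^{(m)}\Pi|\le(C\delta)^K\max_{n^2\le M\le4n^2}|\mathbf E^{(M)}\Pi| .
$$

*Proof.* By homogeneity,
$$
\varphi(M):=M^{K/2}\,\mathbf E^{(M)}\Pi=\mathbf E\,\Pi\Big(\sum_{j\le M}W_j,\ \sum_{j\le M}\alpha_j,\ \sum_{j\le M}\mathbf E\langle Z_j^3\rangle\Big).
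$$
Expand the three sums, and group the terms according to which indices coincide. By (5) and $\mathbf E\alpha_j=0$, a term vanishes if some index carries total weight $1$ or $2$. A pattern with $i$ distinct indices occurs $M(M-1)\cdots(M-i+1)$ times, and its value does not depend on $M$. Hence $\varphi$ is a polynomial of degree at most $d=\lfloor K/3\rfloor$. It vanishes if $d=0$.

For $d\ge1$, let $h=\lceil n^2/d\rceil$, and take the nodes $M_i=\lceil n^2\rceil+ih$ for $0\le i\le d$. They lie in $[n^2,4n^2]$, and $m\ge4n^2$. Lagrange interpolation gives
$$
|\varphi(m)|\le\max_i|\varphi(M_i)|\sum_{i=0}^d\frac{(m/h)^d}{i!\,(d-i)!}\le\Big(\frac{2em}{n^2}\Big)^{K/3}\max_i|\varphi(M_i)| .
$$
Divide by $m^{K/2}$, and use $M_i^{K/2}\le(2n)^K$. ∎

Define matrices $D_\ell$ by
$$
\sum_{\ell\ge0}D_\ell t^\ell=(1-tY+at^2+\kappa t^3)^{-1}.
$$
Then $D_0=I$, and $D_\ell$ is a sum of at most $2^\ell$ signed monomials $Y^ia^j\kappa^h$ of weight $\ell$.

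**Proposition 11.** *Let $\Phi_1,\dots,\Phi_u$ be expressions of the form $\langle D_{\ell_1}\cdots D_{\ell_s}\rangle$, each of positive weight, with total weight $K\le\Lambda n$. If $l$ of them have the form $\langle D_k\rangle$, then*
$$
\Big|\mathbf E^{(m)}\prod_v\Phi_v\Big|\le(C\delta)^K(K/n)^{u+l}.
$$

*Proof.* Work first with $M\in[n^2,4n^2]$ summands. Measure a quantity of weight $k$ in the norm of $L^{2K/k}$. By Hölder's inequality, these norms are submultiplicative.

By Lemma 9, each factor $\langle Y^i\rangle$, $a$ or $\kappa$, of weight $w\ge1$, has norm at most $C^wK/n$. Recall that $K/n\le\Lambda$. So the normalized trace of a monomial of weight $k\ge1$ has norm at most $C^kK/n$. If it has at least two such factors, its norm is at most $C^k(K/n)^2$.

In $\langle D_k\rangle$, the terms with just one factor add up to the quantity in (13). Thus $\langle D_k\rangle$ has norm at most $C^k(K/n)^2$. Multiplying these bounds gives $|\mathbf E^{(M)}\prod_v \Phi_v|\le C^K(K/n)^{u+l}$. Now apply Lemma 10. ∎

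#### 4.1.4. Step 3: The ribbon graph expansion

*Proof of Theorem 5.* Replace $X$ by $G+Y$, using (6). By (7), $P_\ell(G+Y)$ is the sum of all words of length $\ell$ in the following five letters.

| Letter | $G$ | $Y$ | $-I$ | $-aI$ | $-\kappa I$ |
|---|---|---|---|---|---|
| Length | 1 | 1 | 2 | 2 | 3 |

Apply Wick's formula to the letters $G$ in the $r$ traces. Each pair of letters takes one of the two terms in (1). Call the pair *straight* for the first term and *twisted* for the second.

A straight pair of adjacent letters in one word evaluates to $I$. Exchanging the first such pair, or the first letter $-I$ if that comes earlier, for the other kind is a sign-reversing involution. We may therefore discard every term that contains either. After summing over the remaining letters other than $G$, each word has the form
$$
D_{\ell_0}GD_{\ell_1}G\cdots GD_{\ell_s}.
$$

*Ribbon graphs.* The pairing glues the $r$ words into a ribbon graph, possibly disconnected or nonorientable. Its faces are the words, its $E$ edges are the pairs, and its $V$ vertices are the closed index loops. Its corners are the gaps between cyclically consecutive letters $G$.

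Each face has a directed root corner, which carries the two labels $\ell_0$ and $\ell_s$. Every other corner carries one label. A word with no $G$ gives an isolated root vertex with one label.

The matrices $D_\ell$ commute. When $J\neq0$, they satisfy $JD_\ell^{\mathsf T}J^{-1}=D_\ell$, and $J^{-1}=\pm J$. So each vertex gives, up to sign, the trace of the product of the $D_\ell$ around it. The value of a term is
$$
\pm N^{V-E}\prod_{j=1}^rb^j_{n_j}\ \mathbf E\prod_v\Big\langle\prod_{\ell\text{ at }v}D_\ell\Big\rangle, \tag{16}
$$
where $n_j\le\Lambda n$ is the length of the $j$th word.

Let $K\le r\Lambda n$ be the sum of all labels. The terms with $K=0$ add up to $\mathbf E\prod_j S^G_{b^j}$, as one sees by setting $Y=a=\kappa=0$. It therefore suffices to prove that, for each $K\ge0$, the absolute values of the terms (16) add up to at most $C(C\delta)^K$.

*Reduction.* Call a vertex *marked* if one of its labels is positive. Call it a *leaf* if it has degree one and no root corner. A leaf arises from a straight pair of consecutive letters $G$. By the cancellation above, every leaf is marked, and so contributes $\langle D_k\rangle$ with $k\ge1$. Let $u$, $l$ and $r_0$ be the numbers of marked vertices, leaves and isolated vertices.

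Suppress each vertex of degree two that is unmarked and has no root corner. The resulting *reduced graph* has $e$ edges and the same excess $\sigma=E-V$. Define
$$
e_*=3\sigma+2r+r_0+u+l .
$$
In the reduced graph, $e-3\sigma=\sum_v(3-\deg v)$. The vertices with root corners contribute at most $2r+r_0$ to this sum. The other marked vertices contribute at most $u+l$. All remaining vertices have degree at least three. Hence $e\le e_*$.

For an isolated vertex with label $\ell$, the coefficient $|b^j_\ell|$ is at most $2^\ell n^{-3}$. For any other face, it is at most $Cn^{-2}$. By Proposition 11, the absolute value of (16) is therefore at most
$$
C(C\delta)^KK^{u+l}\,n^{-e_*}, \tag{17}
$$
with the convention $0^0=1$.

*Counting.* A term is determined by its rooted reduced graph, its labels, and the lengths of the $e$ reduced edges. We count these in reverse order.

The lengths are positive integers with sum at most $r\Lambda n$. Choose $C_1$ so that $C_1n$ exceeds both $r\Lambda n$ and every possible value of $e_*$. Since $x^j/j!$ increases in $j$ for $j\le x$, the number of choices is at most
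$$
(C_1n)^e/e!\le(C_1n)^{e_*}/e_*! .
$$
This cancels the power of $n$ in (17).

The reduced graph has at most $2e+r$ labels. They can be chosen with sum $K$ in at most $2^{K+2e+r}$ ways.

Put $c=\sigma+r$. The reduced graph has at most $r$ components, so its cycle rank $c'$ satisfies $0\le c'\le \min(c,e)$. Choose a spanning forest, and orient the vertices so that no edge of the forest is twisted. A walk around the trees meets $2e$ symbols of three kinds: first and second passages along a tree edge, and ends of other edges. The $2c'$ ends can be paired and twisted in at most $(4c')^{c'}$ ways. The division into components and the directed root corners add at most $C(e+1)^{2r}$ choices. So there are at most $C^{e+1}c^c$ rooted reduced graphs with given $e$ and $c$.

Finally, let $j=u+l$. Since $3c+j-r\le e_*\le3c+j$,
$$
\frac1{e_*!}\le\frac{C^{c+j+1}}{(3c)!\,j!}.
$$
For given $c$ and $j$, the sums over $e$, $r_0$ and $u$ cost another factor $C^{c+j+1}$. The total for given $K$ is thus at most
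$$
C(C\delta)^K\sum_{c\ge0}\frac{(Cc)^c}{(3c)!}\sum_{j\ge0}\frac{(CK)^j}{j!}\le C'(C'\delta)^K .
$$
This is the required bound. ∎

### 4.2. Proofs from Section 3

*Proof of Lemma 6.* Let $x(t)=t^{-1}+(1+a)t+\kappa t^2$. By (7), $(x(t)-x)^{-1}=\sum_\ell t^{\ell+1}P_\ell(x)$ for small $t$. Let $\mathsf F$ be any polynomial. Cauchy's formula on the image of a small circle, followed by integration by parts, shows that the coefficient of $P_\ell$ in $\mathsf F'$ is
$$
\frac{\ell+1}{2\pi\mathrm i}\oint\mathsf F(x(t))\,t^\ell\,dt .
$$
The integrand is a Laurent polynomial, so we may integrate over $t=e^{\mathrm i\theta}$.

Put $\gamma=1+a/2$, and let $\mathsf p$ be a primitive of $p$. Then
$$
\frac{x(e^{\mathrm i\theta})-\kappa}{\gamma}=2\cos\theta+\varepsilon,\qquad \varepsilon=\frac{2\mathrm i\sin\theta}{\gamma}\Big(\frac a2+\kappa e^{\mathrm i\theta}\Big),\qquad|\varepsilon|\le\frac{6|\sin\theta|}n ,
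$$
and
$$
b_\ell(a,\kappa)=\frac{(\ell+1)\gamma}{2\pi}\int_{-\pi}^{\pi}\mathsf p(2\cos\theta+\varepsilon)\,e^{\mathrm i(\ell+1)\theta}\,d\theta . \tag{18}
$$
This is holomorphic in $(a,\kappa)$. We must show that the integral is $O(n^{-3})$.

Let $h(\theta)=(1+n^2\sin^2\theta)^{-2}$, so that $\int h(\theta)\sin^2\theta\,d\theta\le Cn^{-3}$. We claim that
$$
|p(z)|\le Ch(\theta)\quad\text{if}\quad|z-2\cos\theta|\le6|\sin\theta|/n+n^{-2}. \tag{19}
$$
To see this, write $w=z-2\cos\theta$. The triangle inequality, and the bound $|A\pm w|\le A\pm\operatorname{Re}w+|w|^2/(2A)$ for $A>0$, give
$$
|z-2|+|z+2|\le4+\min\Big(2|w|,\ \frac{|w|^2}{2\sin^2\theta}\Big)\le4+\frac{25}{n^2}.
$$
If $z=2\cos\theta'$, the left side equals $4\cosh\operatorname{Im}\theta'$. Hence $|\operatorname{Im}\theta'|\le4/n$.

By Bernstein's lemma, a polynomial of degree $d$ that is bounded by $1$ on $[-2,2]$ is bounded by $e^{d|\operatorname{Im}\theta'|}$ at $z$. Applying this to $p$ and to $n^4(4-z^2)^2p(z)$ gives
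$$
|p(z)|\le C\min\big(1,\ n^{-4}|4-z^2|^{-2}\big).
$$
When $n|\sin\theta|\ge12$, we have $|4-z^2|\ge\sin^2\theta$. This proves (19).

By Cauchy's estimate, $|p'|\le Cn^2h(\theta)$ on the segment from $2\cos\theta$ to $2\cos\theta+\varepsilon$. Therefore
$$
\mathsf p(2\cos\theta+\varepsilon)=\mathsf p(2\cos\theta)+p(2\cos\theta)\,\varepsilon+O\big(h(\theta)\sin^2\theta\big).
$$
The remainder contributes $O(n^{-3})$ to the integral in (18). For the other two terms, define
$$
I_j=\int_{-\pi}^\pi p(2\cos\theta)\sin\theta\,\sin j\theta\,d\theta .
$$
Since $|\sin j\theta|\le j|\sin\theta|$, we have $|I_j|\le Cjn^{-3}$. By integration by parts, the first term contributes $2I_{\ell+1}/(\ell+1)$. By parity, the second contributes $-(aI_{\ell+1}+2\kappa I_{\ell+2})/\gamma$. Both are $O(n^{-3})$, because $\ell\le\Lambda n$. ∎

## 5. Extension to several sums

Let $(Z^1,\dots,Z^h)$ be jointly distributed isotropic matrices of norm at most $B$, with $h$ fixed. Their sizes $N_i$ and symmetry types may differ. Form $X^1,\dots,X^h$ from $m$ independent copies of this tuple.

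**Theorem 12.** *Suppose that $\mathbf E\,Z^i\otimes Z^{i'}=0$ for $i\ne i'$, that $\min_i N_i\to\infty$, and that $m/\max_i N_i^{2/3}\to\infty$. Then the conclusion of Theorem 1 holds jointly for $X^1,\dots,X^h$, with independent Gaussian matrices $G^1,\dots,G^h$.*

*Proof.* Carry out the construction of Section 2 with independent Gaussian variables for each $i$. Put $n_i=N_i^{1/3}$ and $\delta=(\max_i n_i^2/m)^{1/6}$.

Lemmas 8 and 9 apply to each $i$ separately, for every $M\ge n_i^2$. The hypothesis gives $\mathbf E\,W^i\otimes W^{i'}=0$ for all $i,i'$. So Lemma 10 holds for polynomials in all the variables $(Y^i,a^i,\kappa^i)$, with the same proof and with $n=\max_i n_i$.

In Proposition 11, let $K_i\le\Lambda n_i$, $u_i$ and $l_i$ refer to the factors that belong to the $i$th sum. Measure such a factor, of weight $k$, in $L^{2hK_i/k}$. The reciprocals of these exponents add up to at most $1/2$. Hölder's inequality and Lemma 10 then give the bound
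$$
\prod_{i=1}^h(C\delta)^{K_i}(K_i/n_i)^{u_i+l_i}.
$$

In Step 3, Wick pairs join only letters from the same sum. The bound on the sum of absolute values is therefore a product of $h$ bounds of the kind proved there. This gives Theorem 5, and hence Proposition 7, for products of statistics of the different $X^i$.

The proof in Section 3 now applies with $\mathcal R$ consisting of $2h$ copies of $\mathbb R$, and with $\Omega$ the intersection of the $h$ events. ∎

## 6. Groups and Pauli strings

*Proof of Corollary 2.* Let $Z=(\rho(g)+\rho(g)^*)/\sqrt2$, with $g$ Haar distributed. Schur orthogonality gives $\mathbf E\rho(g)=0$ and
$$
\mathbf E\,\rho_{ab}\,(\rho^*)_{cd}=\delta_{ad}\delta_{bc}/N .
$$
For complex type, it also gives $\mathbf E\rho_{ab}\rho_{cd}=0$. For real or quaternionic type, choose an orthonormal basis in which $\rho=J\bar\rho J^{-1}$, with the corresponding $J$. Then $\mathbf E\rho_{ab}\rho_{cd}=J_{ac}J_{bd}/N$ and $Z=JZ^{\mathsf T}J^{-1}$. In every case $Z$ is isotropic, and $\|Z\|\le\sqrt2$. Also
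$$
\langle Z^2\rangle=1+\frac{\operatorname{Re}\chi(g^2)}N,\qquad \mathbf E\langle Z^3\rangle=\frac{\mathbf E\chi(g^3)}{\sqrt2\,N}.
$$
Theorem 1 now gives the first assertion.

The mean $\mathbf E\chi(g^2)$ is the Frobenius–Schur indicator, which lies in $\{0,\pm1\}$. Under (4), both $a$ and $\kappa$ are therefore $O_{\mathbf P}(N^{-1}+N^{-1/3}m^{-1/2})=o_{\mathbf P}(N^{-2/3})$. Replacing $\sqrt{2m}$ by $\sqrt{2m-1}$ moves the edge by $O_{\mathbf P}(1/m)$, which is negligible as well.

If $\rho'$ is equivalent to neither $\rho$ nor $\bar\rho$, Schur orthogonality gives $\mathbf E\,Z\otimes Z'=0$. The last assertion follows from Theorem 12. ∎

*Proof of Corollary 3.* We use the Steinberg representation, of dimension $p$, and the irreducible principal series representations that are trivial on the center, of dimension $p+1$. There are $p/4+O(1)$ inequivalent representations of the second kind. All of these are of real type, and their characters satisfy $|\chi|\le2$ off the center.

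If $g^2$ or $g^3$ is central, then $\operatorname{tr}g\in\{0,\pm1,\pm2\}$. This event has probability $O(1/p)$. Hence $\mathbf E|\chi(g^2)|^2=O(p)$ and $\mathbf E\chi(g^3)=O(1)$, so (4) holds.

The nontrivial eigenvalues of the Schreier graph are those of $A_\rho$ for the Steinberg representation. Since $F_1$ is continuous, part (i) follows from Corollary 2.

If the Cayley graph is Ramanujan, then $\lambda_1(A_\rho)\le2\sqrt{2m-1}$ for each of the principal series representations above. Choose $h$ of them. By asymptotic independence, the probability of these $h$ events tends to $F_1(0)^h$. As $h$ is arbitrary, part (ii) follows. ∎

*Proof of Corollary 4.* The $N^2$ Pauli strings form an orthogonal basis of the Hermitian matrices, and $Q^2=I$ for each of them. Hence $\sum_QQ_{ab}Q_{cd}=N\delta_{ad}\delta_{bc}$. So $Z=s_1Q_1$ is isotropic with $J=0$ and $\|Z\|=1$. Since $\langle Z^2\rangle=1$ and $\mathbf E\langle Z^3\rangle=0$, we have $a=\kappa=0$, and Theorem 1 applies. ∎
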